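\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\pfrak}{\mathfrak{p}}
\newcommand{\Pfrak}{\mathfrak{P}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\Norm}{\mathrm{Norm}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\begin{document}
\title{Optimal exponents for Thue--Mahler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Thue--Mahler equations, Hall--Lang conjecture, Vojta's inequality, braid groups}

\begin{abstract}
Let $F$ be an integral binary form of degree $n\ge 3$, height $H$ and non-zero discriminant. We prove the effective bound $\max\{|x|,|y|\}^{n-2-\epsilon}\ll_{n,\epsilon}H^{2n-3}\,\rad(F(x,y))$ for all coprime $x,y$ with $F(x,y)\ne0$. The bound extends to number fields, and in that generality both exponents are optimal in every degree. As an application, the integer points of $y^2=x^3+Ax+B$ satisfy $|x|\ll_\epsilon|4A^3+27B^2|^{2+\epsilon}$, which determines the exponent in the Hall--Lang conjecture. The arithmetic input is the effective Vojta inequality of a recent preprint of OpenAI. To treat its exceptional sets without loss, we prove a Milnor--Wood inequality for subvarieties of any dimension in the space of configurations of $n$ points.
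\end{abstract}

\maketitle

\section{Introduction}

Pasten \cite{Pasten} recently bounded the solutions of cubic Thue--Mahler equations with a power saving in the regulator. Here we treat forms of any degree and obtain a bound that is polynomial in the coefficients and in the primes, with the best possible exponents. We describe some consequences first and then state the main theorem.

Our upper bounds use the effective form of Vojta's conjecture from the December 2026 preprint \cite{OpenAI}; a proof was also announced by Alp\"oge \cite{Alpoge}. We quote it as Theorem \ref{ThmVojta}, and it is the only unpublished result on which our proofs rely. Theorems \ref{ThmOptimal} and \ref{ThmGeom} are independent of it.

\subsection{Mordell's equation and the Hall--Lang conjecture}
For the integer solutions of $y^2=x^3+k$ with $k\neq 0$, Baker \cite{Baker} bounded $\log|x|$ by a power of $|k|$. Stark \cite{Stark} obtained the exponent $1+\epsilon$ and Pasten \cite{Pasten} the exponent $1/2+\epsilon$. The $abc$ inequality, which is a case of Theorem \ref{ThmVojta}, now gives Hall's bound $|x|\ll_\epsilon|k|^{2+\epsilon}$ by a classical argument. The exponent $2$ is optimal by Danilov \cite{Danilov}.

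For the general equation $y^2=x^3+Ax+B$, Lang \cite{Lang} conjectured that
$$
|x|\ll\max\{|A|^3,|B|^2\}^{c}
$$
for some absolute $c$. A probabilistic argument of Stark suggests $c=5/3+\epsilon$, but Elkies found a family that forces $c\ge2$; see \cite{Watkins}. We show that no family does better.

\begin{theorem}[Integral points on elliptic curves]\label{ThmElliptic}
Let $A,B\in\Z$ with $\Delta=4A^3+27B^2\ne0$, and let $\epsilon>0$. The integer solutions of $y^2=x^3+Ax+B$ satisfy
$$
|x|\ll_\epsilon|\Delta|^{2+\epsilon}
$$
with an effective constant. The exponent $2$ cannot be lowered, even if $|\Delta|$ is replaced by $\max\{|A|^3,|B|^2\}$.
\end{theorem}

\subsection{Discriminants and rational approximation}
Gy\H{o}ry \cite{Gyory} proved effectively that the monic integer polynomials of given non-zero discriminant fall into finitely many classes under translation. Hall's bound and Theorem \ref{ThmElliptic} come from degrees $3$ and $4$ of the following quantitative form, in which the exponent does not depend on the degree.

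\begin{theorem}[Polynomials of given discriminant]\label{ThmDisc}
Let $\theta_1,\dots,\theta_n$ be the roots of a monic integer polynomial of degree $n\ge3$ and discriminant $D\ne0$. Then, effectively,
$$
\max_{i,j}|\theta_i-\theta_j|\ll_{n,\epsilon}|D|^{1+\epsilon}.
$$
\end{theorem}

We also obtain Roth's theorem with an explicit polynomial dependence on the number being approximated.

\begin{theorem}[Uniform Roth inequality]\label{ThmRoth}
Let $\alpha$ be algebraic of degree $n\ge3$, and suppose that its minimal polynomial over $\Z$ has coefficients bounded by $H$. For coprime integers $x,y$ with $y\ne0$ we have, effectively,
$$
|\alpha-x/y|\gg_{n,\epsilon}H^{-(2n-2)}\max\{|x|,|y|\}^{-2-\epsilon}.
$$
\end{theorem}

\subsection{Thue--Mahler equations}
Write $\rad(m)$ for the product of the primes dividing $m$.

\begin{theorem}[Bound for Thue--Mahler equations, version 1]\label{ThmTM1}
Let $F\in\Z[U,V]$ be a form of degree $n\ge3$ and discriminant $D\ne0$, with coefficients of absolute value at most $H$. Let $x,y$ be coprime integers with $F(x,y)\ne0$ and put $X=\max\{|x|,|y|\}$. For every $\epsilon>0$ we have
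\begin{equation}\label{EqnMain}
X^{n-2-\epsilon}\ll_{n,\epsilon}H^{2n-3}\,\rad(F(x,y))
\end{equation}
and
\begin{equation}\label{EqnMainD}
X\ll_{n,\epsilon}H\cdot\rad(D\,F(x,y))^{1/(n-2)+\epsilon}.
\end{equation}
The constants are effective and depend only on $n$ and $\epsilon$.
\end{theorem}

Thus, if $F(x,y)=wm$ with $w$ supported on the primes $p_1,\dots,p_r$, then
$$
\log X\le\frac{1+\epsilon}{n-2}\Big((2n-3)\log H+\log|m|+\sum_{i=1}^r\log p_i\Big)+O_{n,\epsilon}(1).
$$
For comparison, Theorem 1.7 of \cite{Pasten} requires $n=3$, and its bound for $\log X$ is roughly linear in the $S$-regulator and in the largest norm of a prime above the $p_i$. The bounds from linear forms in logarithms in higher degree \cite{BugeaudGyory} also involve these quantities.

Theorem \ref{ThmTM1} is the rational case of our main result. For a finite set $S$ of primes of a number field $K$ of discriminant $D_K$, put
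$$
\kappa(K,S)=\frac1{[K:\Q]}\Big(\log|D_K|+\sum_{\pfrak\in S}\log\Norm(\pfrak)\Big).
$$
For a form $F$ over $K$ and $P\in\Pro^1(K)$ with $F(P)\ne0$, let $S(F,P)$ be the set of primes $\pfrak$ that divide $F(P)$ once $F$ and $P$ are scaled to be primitive at $\pfrak$.

\begin{theorem}[Bound for Thue--Mahler equations, version 2]\label{ThmTM2}
Let $n\ge3$, $r\ge1$ and $\epsilon>0$. There is an effective constant $C=C(n,r,\epsilon)$ with the following property. If $[K:\Q]\le r$, if $F\in K[U,V]$ is a form of degree $n$ with non-zero discriminant, and if $P\in\Pro^1(K)$ is not a zero of $F$, then
$$
(n-2-\epsilon)h(P)\le(2n-3)h(F)+\kappa(K,S(F,P))+C.
$$
\end{theorem}

Neither $n-2$ nor $2n-3$ can be improved in this statement, for any $n$.

\begin{theorem}[Optimality]\label{ThmOptimal}
Let $n\ge3$.
\begin{itemize}
\item[(a)] For each $F$ as in Theorem \ref{ThmTM1}, infinitely many coprime pairs satisfy $\rad(F(x,y))\ll_FX^{n-2}$.
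\item[(b)] There are a number field $K$ and a sequence of pairs $(F,P)$ over $K$, as in Theorem \ref{ThmTM2}, with $h(P)=3h(F)+O(1)\to\infty$ and
$$
(n-2)h(P)\ge(2n-3)h(F)+\kappa(K,S(F,P))-O(1).
$$
One can take $K=\Q$ for $n=3$, for $n=4$, and for infinitely many other $n$.
\item[(c)] There are infinitely many irreducible $F\in\Z[U,V]$ of degree $n$ for which $F(x,y)=1$ has a solution with $X\gg_nH^2$.
\end{itemize}
\end{theorem}

Two finer questions are left open. If only the field $\Q$ is allowed, the best exponent of $H$ in \eqref{EqnMain} lies between $2n-4$ and $2n-3$ by (c), and we determine it only for the degrees given in (b). For the equation $F(x,y)=1$, the best exponent in $X\ll H^c$ lies between $2$ and $2+1/(n-2)$.

\subsection{About the proofs}
For a fixed $F$, the deduction of $X^{n-2-\epsilon}\ll_{F,\epsilon}\rad(F(x,y))$ from $abc$ is due to Elkies, Langevin and Granville \cite{Elkies,Langevin,Granville}. It uses a Belyi map depending on $F$ and does not give a polynomial dependence on $H$. Cubic forms are an exception: for them the syzygy between the covariants reduces the problem directly to $abc$. See also \cite{Chudnovsky} for an explicit polynomial bound when $F$ is a totally real cubic and $F(x,y)=1$. The substance of our upper bounds is therefore in degree $n\ge4$.

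Applied on $\Pro^n\times\Pro^1$, Vojta's inequality gives \eqref{EqnMain} with $H^n$ in place of $H^{2n-3}$, but only outside a closed set of pairs $(F,P)$. Theorem \ref{ThmOptimal} shows that this set matters. A plain induction over it produces an exponent of $H$ that depends on $\epsilon$ and on the exceptional sets, much as in the theorems on moving targets \cite{VojtaMoving,Yamanoi}. To get the exact exponent we need a sharp lower bound for the canonical class of \emph{every} subvariety that could occur. This is Theorem \ref{ThmGeom}. It yields the following extension of the $abc$ inequality, which is the case $n=3$.

\begin{theorem}[Heights of differences]\label{ThmDiff}
Let $L$ be a number field of degree at most $r$ and let $\theta_1,\dots,\theta_n\in L$ be distinct, with $n\ge3$. Let $S$ be a finite set of primes of $L$ such that, at each prime outside $S$, all the $\theta_i-\theta_j$ with $i\ne j$ have the same valuation. Let $h(\theta)$ be the height of the projective point $[\theta_i-\theta_j]_{i<j}$. Then, effectively,
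$$
(1-\epsilon)h(\theta)\le\kappa(L,S)+O_{n,r,\epsilon}(1).
$$
\end{theorem}

To reach Theorem \ref{ThmTM2} we send the solution $P$ to infinity, as in \cite{BombieriSchmidt,Pasten}, and take the $\theta_i$ to be the roots of $F$.

For curves, Theorem \ref{ThmGeom} is a form of the Milnor--Wood inequality \cite{Milnor,Wood} for the twist number of braids \cite{Malyutin}; compare \cite{Feller}. The difficulty lies in higher dimension, and there we adapt several known ideas. Thurston proved the Milnor--Wood inequality using measures on circles and the isoperimetric inequality (see \cite{AMN}), and the $2$-form that we use is Kontsevich's \cite{Kontsevich}. Our measures come from square-integrable holomorphic sections, which we obtain by Kazhdan's method of passing to the limit in a tower of covers \cite{Kazhdan}. The use of subadjunction on a component of a base locus follows Takayama \cite{Takayama}.

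\subsection{Notation}
Heights are absolute and logarithmic, and $h(F)$ is the height of the projective point formed by the coefficients of $F$. For a place $v$ of a number field $L$, the absolute value $|\cdot|_v$ extends a standard one on $\Q$, and $n_v=[L_v:\Q_v]/[L:\Q]$. Varieties are irreducible unless stated otherwise. Line bundles are written additively, and $K_W$ is the canonical class of $W$. A class is \emph{pseudo-effective} if it is a limit of classes of effective $\R$-divisors.

\section{Preliminaries}

\subsection{Number field bounds}

\begin{lemma}\label{LemmaKappa}
Let $L/K$ be an extension of number fields of degree $m$. Let $S$ be a finite set of primes of $K$ and $S_L$ the set of primes of $L$ above $S$. Then $\kappa(K,S)\le\kappa(L,S_L)$. If the primes outside $S$ are unramified in $L$, then $\kappa(L,S_L)\le\kappa(K,S)+\log m!$.
\end{lemma}
\begin{proof}
Let $\mathfrak D$ be the different of $L/K$ and $e_\Pfrak$ the ramification indices. Then
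$$
[L:\Q]\big(\kappa(L,S_L)-\kappa(K,S)\big)=\log\Norm(\mathfrak D)-\sum_{\Pfrak\in S_L}(e_\Pfrak-1)\log\Norm(\Pfrak).
$$
Now use $e_\Pfrak-1\le v_\Pfrak(\mathfrak D)\le e_\Pfrak-1+v_\Pfrak(e_\Pfrak)$; see \cite[III, \S6]{Serre}.
\end{proof}

\subsection{Vojta's inequality}
The next statement, without effectivity, was conjectured in \cite{Vojta}. It is Theorem A of \cite{OpenAI} over the base field $\Q$, in the formulation recorded in \cite[Theorem 2.2]{JOP}.

\begin{theorem}[Effective truncated height inequality]\label{ThmVojta}
Let $W$ be a smooth projective variety over $\Q$, let $E$ be a reduced divisor with geometric normal crossings, and let $A$ be a big line bundle. Fix height functions and a proper model of $W$ over some ring $\Z[1/q]$. For an algebraic point $x\notin E$, let $S_E(x)$ be the set of primes of $\Q(x)$, not dividing $q$, at which $x$ reduces into the closure of $E$. Given $r\ge1$ and a rational $\eta>0$, one can compute a proper closed subset $Z\supseteq E$ of $W$ and a constant $C$ such that
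$$
h_{K_W+E}(x)\le\kappa(\Q(x),S_E(x))+\eta\,h_A(x)+C
$$
for all $x\notin Z$ with $[\Q(x):\Q]\le r$.
\end{theorem}

\subsection{Ordering braids}
Let $\Br_n$ be the braid group, with standard generators $\sigma_1,\dots,\sigma_{n-1}$. It is residually finite, since it embeds in the automorphism group of a free group of rank $n$. The full twist $z=(\sigma_1\cdots\sigma_{n-1})^n$ is central. By Dehornoy's theorem \cite{Dehornoy}, $\Br_n$ has a left-invariant total order in which every word containing $\sigma_1$ but not $\sigma_1^{-1}$ represents an element $>1$.

\begin{lemma}\label{LemmaBraid}
For each $\gamma\in\Br_n$ there is a unique integer $\fl\gamma$ with $z^{\fl\gamma}\le\gamma<z^{\fl\gamma+1}$. We have
\begin{equation}\label{EqnFloor}
\fl{\gamma\gamma'}-\fl\gamma-\fl{\gamma'}\in\{0,1\}.
\end{equation}
If $\gamma$ is conjugate to $z^e\beta$, where $\beta$ can be written without $\sigma_j^{\pm1}$ for some $j$, then $\fl\gamma\le e\le\fl\gamma+1$.
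\end{lemma}
\begin{proof}
Since $z$ is central, the elements lying between two powers of $z$ form a subgroup, on which \eqref{EqnFloor} holds. This subgroup contains $\sigma_1\cdots\sigma_{n-1}$. It also contains every $\beta\in\langle\sigma_2,\dots,\sigma_{n-1}\rangle$, because $z\beta^{\pm1}>1$ gives $z^{-1}<\beta<z$. Hence it is all of $\Br_n$.

By \eqref{EqnFloor}, the limit $\tau(\gamma)=\lim_k\fl{\gamma^k}/k$ exists and lies in $[\fl\gamma,\fl\gamma+1]$. Moreover, $\tau$ is invariant under conjugation and additive on commuting elements. We have $\tau(z)=1$, and $\tau$ vanishes on $\langle\sigma_2,\dots,\sigma_{n-1}\rangle$. A braid written without $\sigma_j^{\pm1}$ is a product of commuting elements of $\langle\sigma_1,\dots,\sigma_{j-1}\rangle$ and $\langle\sigma_{j+1},\dots,\sigma_{n-1}\rangle$, and each of these is conjugate into $\langle\sigma_2,\dots,\sigma_{n-1}\rangle$. Thus $\tau(\gamma)=e$ in the last assertion.
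\end{proof}

\subsection{Nef divisors that are not ample}

\begin{lemma}\label{LemmaNull}
Let $Y$ be a complex projective variety with canonical singularities, and let $\Lcal$ be a nef $\R$-Cartier divisor on $Y$ that is not ample. There are a subvariety $Z\subseteq Y$ of dimension $v\ge1$ and a real number $\lambda$ such that $\Lcal^v\cdot Z=0$ and, on any resolution $Z'$ of $Z$,
$$
K_{Z'}\cdot\alpha\le(K_Y+\lambda\Lcal)\cdot\alpha
$$
whenever $\alpha$ is a product of $v-1$ nef classes pulled back from $Y$.
\end{lemma}
\begin{proof}
If $\Lcal$ is not big, take $Z=Y$ and $\lambda=0$. Suppose that $\Lcal$ is big. Its augmented base locus $\mathbf B_+(\Lcal)$ is then a non-empty proper closed set. By \cite{Birkar}, it is the union of the positive-dimensional subvarieties on which $\Lcal$ is not big. Let $Z$ be an irreducible component. If $\Lcal|_Z$ were big, the same theorem applied to $Z$ would show that those subvarieties miss a general point of $Z$. Hence $v\ge1$ and $\Lcal^v\cdot Z=0$.

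Choose a small ample $\R$-divisor $A$ such that $\Lcal-A$ is a $\Q$-divisor. For sufficiently divisible $m$, the base locus of $|m(\Lcal-A)|$ is $\mathbf B_+(\Lcal)$; see \cite[\S1]{ELMNP}. Let $c>0$ be the log canonical threshold of the base ideal at the generic point of $Z$. Let $\Delta$ be $c/k$ times the sum of $k>c$ general members of this linear system. Then $(Y,\Delta)$ is log canonical at the generic point of $Z$, and $Z$ is a log canonical centre.

In this situation Kawamata's subadjunction, in the form of \cite[Theorem 1.1]{FH}, gives
$$
(K_Y+\Delta)|_{Z^\nu}\sim_\R K_{Z^\nu}+B+M
$$
on the normalization $Z^\nu$. Here $B$ is effective and $M$ is the push-forward of a nef divisor from a birational model. Now intersect with $\alpha$ and use the projection formula. As $\Delta\equiv cm(\Lcal-A)$, we get the claim with $\lambda=cm$.
\end{proof}

\section{Subvarieties of the configuration space}

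\subsection{Setup}
In this section we work over $\C$. For $n\ge3$ let $\Pi_n\cong\Pro^{n-2}$ be the space of lines in $\C^n/\C(1,\dots,1)$. The differences $\theta_i-\theta_j$ of the coordinates are sections of $\mathcal O(1)$ with no common zero. Let $M_n\subseteq\Pi_n$ be the open set where the $\theta_i$ are distinct. We write $\psi$ for $\mathcal O(1)$ and for its pull-backs. Our goal is the following result.

\begin{theorem}[Milnor--Wood inequality in any dimension]\label{ThmGeom}
Let $W$ be a smooth projective variety of positive dimension, and let $g:W\to\Pi_n$ be a morphism that is generically finite onto its image. Let $E$ be a reduced divisor with $g(W-E)\subseteq M_n$. Then $K_W+E-\psi$ is pseudo-effective.
\end{theorem}

Normalizing $\theta_1=0$ and $\theta_2=1$ identifies the space of $n$-tuples of distinct complex numbers with $M_n\times\C\times\C^\times$. Hence the pure braid group is $\Gamma\times\langle z\rangle$, where $\Gamma=\pi_1(M_n)$. For $y,y'$ in one fibre of the universal covering of $M_n$, let $[y,y']\in\Gamma$ be the deck transformation taking $y'$ to $y$. It is locally constant in $(y,y')$ and satisfies $[y,y'][y',y'']=[y,y'']$. The \emph{$\Gamma$-covering} of a space mapping to $M_n$ is the pull-back of the universal covering. It may be disconnected.

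\subsection{Outline of the argument}
We first show that a line bundle on a curve with a square-summable section on the $\Gamma$-covering has degree at least $\frac12\deg\psi$, up to a boundary term. Next, given a nef class $\Lcal$ of volume zero on a $d$-fold $W$, Riemann--Roch provides such sections for line bundles whose degree against $\Lcal^{d-1}$ is barely more than that of $\frac12K_W$. The two factors $\frac12$ cancel. Finally, we take $\Lcal$ to be $K_Y-t\psi$ at the nef threshold $t$ of a suitable Kummer cover $Y$, on which the boundary terms are negligible.

\subsection{Lower bound: curves}

\begin{proposition}\label{PropCurve}
Let $C$ be a smooth projective curve, $g:C\to\Pi_n$ a morphism, and $\Sigma\subset C$ a finite set with $g(C-\Sigma)\subseteq M_n$. Let $A$ be a line bundle on $C$ with a smooth Hermitian metric. Suppose that $A$ has a holomorphic section $f\not\equiv0$ on the $\Gamma$-covering of $C-\Sigma$ such that $\sum_{y\mapsto x}\|f(y)\|^2$ is bounded for $x\in C-\Sigma$. Then
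$$
\deg\psi\le2\deg A+\#\Sigma.
$$
\end{proposition}
\begin{proof}
\emph{Step 1: probability measures on the fibres.} Trivialize $A$ and the covering over a disc in $C-\Sigma$ with coordinate $\zeta$. Then $f=(f_y)_y$ is a non-zero holomorphic map to $\ell^2$, whose norm we denote by $|f|$. Put $p_y=|f_y|^2/|f|^2$. At a zero of $f$ we first divide $f$ by a power of a local parameter, so the $p_y$ are smooth. They do not depend on the trivialization of $A$, and $\sum_yp_y=1$.

With $a=\langle f',f\rangle/|f|^2$ we have
$$
\partial_\zeta p_y=\frac{\overline{f_y}\,(f_y'-af_y)}{|f|^2},\qquad
\partial_\zeta\partial_{\bar\zeta}\log|f|^2=\frac{|f'-af|^2}{|f|^2}.
$$
Put $\ell=\sum_y|\nabla p_y|=2\sum_y|\partial_\zeta p_y|$. By Cauchy--Schwarz, $\ell^2$ is at most the Laplacian of $\log|f|^2$. The local functions $\log|f|^2$ are subharmonic and bounded above near $\Sigma$, so they extend subharmonically across $\Sigma$. Their Laplacians glue to a positive measure on $C$ of mass $4\pi\deg A$. Hence the conformally invariant integral of $\ell^2$ satisfies
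\begin{equation}\label{EqnEnergy}
\int_{C-\Sigma}\ell^2\le4\pi\deg A.
\end{equation}

Fix $\delta>0$. By \eqref{EqnEnergy}, Cauchy--Schwarz and the divergence of $\int_0d\rho/\rho$, there are arbitrarily small circles about each point of $\Sigma$ with $\oint\ell\,|d\zeta|<\delta$. Choose such circles, and let $C_0$ be the compact surface obtained by removing the discs that they bound.

The series $\sum p_y$ and $\sum|\nabla p_y|$ converge locally uniformly, because $f$ and $f'$ are continuous with values in $\ell^2$. On the covering of $C_0$, take compactly supported cut-off functions with uniformly bounded gradients that equal $1$ on an exhausting sequence of compact sets. Multiply $p$ by one of them and renormalize on each fibre. In this way we may assume that $p$ has compact support over $C_0$, that $\sum_yp_y=1$, and that
\begin{equation}\label{EqnCut}
\int_{C_0}\ell^2\le4\pi\deg A+\delta,\qquad\oint\ell\,|d\zeta|<\delta\ \text{ on each boundary circle}.
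\end{equation}
Holomorphy is not used from here on.

\emph{Step 2: a $1$-form.} For $y\ne y'$ in one fibre put $b(y,y')=\fl{[y,y']}+\frac12$, and put $b(y,y)=0$. Then
$$
\eta=\sum_{y,y'}b(y,y')\,p_y\,dp_{y'}
$$
is a smooth $1$-form on $C_0$. Locally, choose a reference sheet $y_0$ and put $k_y=\fl{[y_0,y]}$. The braids $u_y=z^{-k_y}[y_0,y]$ are distinct, since $\Gamma\cap\langle z\rangle=1$, and they satisfy $1\le u_y<z$. Order the sheets by the values of $u_y$, and let $\sgn(y,y')$ be $1$, $0$ or $-1$ according as $y<y'$, $y=y'$ or $y>y'$.

If $y<y'$ then $u_y<u_{y'}<u_yz$, so $1<u_y^{-1}u_{y'}<z$. It follows that
$$
b(y,y')=k_{y'}-k_y+\tfrac12\sgn(y,y').
$$
Using $\sum p_y=1$ and $\sum dp_y=0$ we obtain
\begin{equation}\label{EqnEta}
\eta=d\Big(\sum_yk_yp_y\Big)+\frac12\sum_{y,y'}\sgn(y,y')\,p_y\,dp_{y'},\qquad
d\eta=\sum_{y<y'}dp_y\wedge dp_{y'}.
\end{equation}
The vectors $\nabla p_y$, taken in order, are the sides of a closed plane polygon of perimeter $\ell$. The density of $d\eta$ is twice the signed area of this polygon. The isoperimetric inequality, which also holds for signed areas of non-simple closed curves, bounds that area by $\ell^2/(4\pi)$. By \eqref{EqnCut},
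\begin{equation}\label{EqnArea}
\Big|\int_{C_0}d\eta\Big|\le2\deg A+\delta.
\end{equation}

\emph{Step 3: the boundary.} With $\theta_1=0$ and $\theta_2=1$, the $\theta_i$ are rational functions on $C$. For $x\in\Sigma$ let $e_x\ge0$ be the largest order of a pole of the $\theta_i$ at $x$. Then $\deg\psi=\sum_xe_x$. If $\zeta$ is a local parameter at $x$, the functions $\zeta^{e_x}\theta_i$ are regular at $x$, and their values there are not all equal. Along a small circle they stay in small disjoint discs about these values. So the braid that they trace is conjugate to one that omits some $\sigma_j$. The braid traced by the $\theta_i$ is $z^{-e_x}$ times this one.

Lift the circle to a path from $y_0$ to $y_1$. Then $\gamma=[y_0,y_1]$ is conjugate to the inverse of the braid traced by the $\theta_i$, and Lemma \ref{LemmaBraid} gives $\fl\gamma\le e_x\le\fl\gamma+1$. Use this path as the reference sheet in \eqref{EqnEta}. The exact term contributes
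$$
\sum_yp_y\big(\fl{[y_1,y]}-\fl{[y_0,y]}\big)
$$
to $\oint\eta$, and by \eqref{EqnFloor} this lies in $[-\fl\gamma-1,-\fl\gamma]$. The other term contributes at most $\delta$ in absolute value, by \eqref{EqnCut}. Thus $|e_x+\oint\eta|\le1+\delta$. Stokes' theorem and \eqref{EqnArea} now give $\deg\psi\le2\deg A+\delta+(1+\delta)\#\Sigma$. Let $\delta\to0$.
\end{proof}

\subsection{Existence of square-integrable sections}

\begin{proposition}\label{PropRR}
Let $W$ be a smooth projective variety of dimension $d\ge1$, let $g:W\to\Pi_n$ be any morphism, and let $E$ be a simple normal crossings divisor with $g(W-E)\subseteq M_n$. Let $\Lcal$ be a nef $\R$-divisor with $\Lcal^d=0$, and put $\alpha=\Lcal^{d-1}$. If $B$ is a line bundle with $(K_W+2B)\cdot\alpha>0$, then
$$
\psi\cdot\alpha\le(2K_W+2B+3E)\cdot\alpha.
$$
\end{proposition}
\begin{proof}
Choose normal subgroups $\Gamma_1\supseteq\Gamma_2\supseteq\cdots$ of $\Gamma$, of finite index $N_i$ and with trivial intersection. Let $\widetilde W$ be the $\Gamma$-covering of $W^\circ=W-E$, and put $W_i^\circ=\widetilde W/\Gamma_i$. Let $W_i\to W$ be a smooth projective compactification of this finite covering; it may be disconnected.

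For a Hermitian line bundle $A$ on $W$, the space $H^0(W_i,K_{W_i}+A)$ consists exactly of the square-integrable holomorphic $A$-valued $d$-forms on $W_i^\circ$. If $(s_j)$ is an orthonormal basis, the Bergman density $\sum_j|s_j|^2$ is invariant under $\Gamma/\Gamma_i$. So it is the pull-back of a density $\beta_i^A$ on $W^\circ$, of total mass $h^0(K_{W_i}+A)/N_i$. At each point, the Bergman density is the maximum of $|s|^2$ over the forms $s$ of norm $1$.

\emph{Step 1: no mass escapes to $E$.} Cover $W$ by finitely many coordinate polydiscs $\{|\zeta_j|<1/2\}$ with the following properties: the coordinates and a trivialization of $A$ extend past the closed unit polydisc, and there $E$ is a union of coordinate hyperplanes. We claim that for $0<r_1,\dots,r_d\le1/2$,
\begin{equation}\label{EqnBergman}
\int_{\{|\zeta_j|<r_j\}}\beta_i^A\ll_A\frac1{\log(1/\min_jr_j)}\qquad\text{uniformly in }i.
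\end{equation}
Let $\Omega$ be a component of the preimage of $\{0<|\zeta_j|<1\}$ in $W_i^\circ$, and let $e$ be its degree. Restricting to $\Omega$ can only increase the Bergman density. Replacing the metric by the trivial one changes it by a bounded factor.

The square-integrable holomorphic $d$-forms on $\Omega$ have the orthogonal basis $\zeta^\lambda\bigwedge_jd\zeta_j/\zeta_j$. Here $\lambda$ runs over the vectors with positive coordinates in a lattice $\Lambda\supseteq\Z^d$ with $[\Lambda:\Z^d]=e$. The proportion of the squared norm of such a form that lies over $\{|\zeta_j|<r_j\}$ is $\prod_jr_j^{2\lambda_j}$. So, up to a constant, the integral in \eqref{EqnBergman} is at most
$$
\frac1e\sum_\lambda\prod_jr_j^{2\lambda_j}
\le\Big(\frac43\Big)^d\frac1e\sum_{\lambda\in\Lambda\cap(0,1]^d}r_1^{2\lambda_1}
\le\Big(\frac43\Big)^d\int_0^1r_1^{2u}\,du.
$$
The last inequality holds because $\lambda_1$ is uniformly distributed on $\{1/e',2/e',\dots,1\}$ for some $e'$. The same estimate holds with any $r_j$ in place of $r_1$, and \eqref{EqnBergman} follows.

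\emph{Step 2: Riemann--Roch.} The function $\chi_i(A)=\chi(W_i,K_{W_i}+A)/N_i$ is a polynomial of degree $d$ in the numerical class of $A$. For ample $A$, Kawamata--Viehweg vanishing gives $\chi_i(A)=h^0(K_{W_i}+A)/N_i$, which is bounded in $i$ by \eqref{EqnBergman}. Ample integral classes are Zariski dense in $N^1(W)_\R$, so the coefficients of the $\chi_i$ are bounded in $i$.

Let $A$ range over a bounded subset of $N^1(W)_\R$. Since $\Lcal^d=0$, Riemann--Roch gives, uniformly in $i$,
\begin{equation}\label{EqnChi}
\chi_i(k\Lcal+A)=\frac{k^{d-1}}{(d-1)!}\Big(A\cdot\alpha+\frac{K_{W_i}\cdot\alpha}{2N_i}\Big)+O(k^{d-2}).
\end{equation}
Ramification divisors are effective, so $K_{W_i}\cdot\alpha\ge N_i\,K_W\cdot\alpha$.

By Dirichlet's approximation theorem, there are arbitrarily large integers $k$ and line bundles $B_k$ whose classes are $k\Lcal+B+o(1)$. Fix a very ample $A_0$ with $B+A_0$ ample. For large $k$, both $B_k+A_0$ and $B_k+2A_0$ are ample. Two general sections of $A_0$ have no common divisor on $W_i$, so they give an exact sequence
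$$
0\to H^0(K_{W_i}+B_k)\to H^0(K_{W_i}+B_k+A_0)^{\oplus2}\to H^0(K_{W_i}+B_k+2A_0).
$$
Together with \eqref{EqnChi} this yields
$$
\frac{h^0(K_{W_i}+B_k)}{N_i}\ge2\chi_i(B_k+A_0)-\chi_i(B_k+2A_0)\ge\frac{k^{d-1}}{(d-1)!}\Big(\tfrac12(K_W+2B)\cdot\alpha+o(1)\Big),
$$
uniformly in $i$. Fix any $k$ so large that the right side is positive.

\emph{Step 3: passage to the limit.} The masses of the $\beta_i^{B_k}$ are bounded away from $0$. By \eqref{EqnBergman}, so are their masses on a suitable compact subset of $W^\circ$. Hence there are $B_k$-valued forms $s_i$ of norm $1$ on $W_i^\circ$, and points $y_i$ in a fixed compact subset of $\widetilde W$, with $|s_i(y_i)|$ bounded away from $0$. Every compact subset of $\widetilde W$ embeds in $W_i^\circ$ for large $i$. By Montel's theorem and Fatou's lemma, a subsequence of the $s_i$ converges to a non-zero square-integrable holomorphic $B_k$-valued $d$-form $s$ on $\widetilde W$.

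Let $x\in W^\circ$ lie in one of the charts of Step 1. Consider the polydisc centred at $x$ whose $j$-th radius is $|\zeta_j(x)|/2$ if $\{\zeta_j=0\}\subseteq E$, and $1/4$ otherwise. Its lifts to $\widetilde W$ are disjoint copies of it. The mean value inequality on these copies shows that $\sum_{y\mapsto x}\|s(y)\|^2$ is bounded on $W^\circ$, when $s$ is measured with a smooth metric on $K_W+E+B_k$.

Let $A$ be an ample $\Q$-divisor, and let $C$ be the intersection of $d-1$ general members of a very ample multiple of $A$. We can choose $C$ to meet the non-empty open set over which $s\ne0$. Proposition \ref{PropCurve} with $\Sigma=C\cap E$ gives
$$
\psi\cdot A^{d-1}\le\big(2(K_W+E+B_k)+E\big)\cdot A^{d-1}.
$$
Let $A\to\Lcal$, and then let $k\to\infty$. Since $B_k\cdot\alpha\to B\cdot\alpha$, the result follows.
\end{proof}

\subsection{Proof of Theorem \ref{ThmGeom}}
Fix an integer $N\ge1$. Embed $\Pi_n$ linearly in $\Pro^{\binom n2-1}$ by the differences. Let $\Pi^{(N)}$ be its preimage under the map that raises the coordinates $w_{ij}$ to the $N$-th power, so that $w_{ij}^N=\theta_i-\theta_j$. The map $\Pi^{(N)}\to\Pi_n$ is finite, and it is \'etale over $M_n$. The hyperplane class $\xi$ of $\Pi^{(N)}$ satisfies $\psi=N\xi$.

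Let $W'$ be a resolution of a component of $W\times_{\Pi_n}\Pi^{(N)}$ that dominates $W$. It is generically finite over its image in $\Pi^{(N)}$, so by \cite[Theorem 1.2]{BCHM} it has a relative canonical model $Y\to\Pi^{(N)}$. This $Y$ is projective and birational to $W'$, it has canonical singularities, and $K_Y$ is relatively ample. Therefore $K_Y-u\psi$ is ample exactly for $u$ in some interval $(-\infty,t)$ with $t\in\R$. We claim that
\begin{equation}\label{EqnThreshold}
t\ge1-2n^2/N.
\end{equation}

The divisor $\Lcal=K_Y-t\psi$ is nef and not ample, while $\Lcal+\xi$ is ample. Take $Z$, $Z'$, $v$ and $\lambda$ from Lemma \ref{LemmaNull}. As $(\Lcal+\xi)^v\cdot Z>0$, there is a largest $\nu\ge0$ with $\Lcal^\nu\xi^{v-\nu}\cdot Z>0$, and $\nu<v$. Put $j=v-\nu-1$, so that $0\le j\le n-3$.

Let $T\subseteq Z'$ be the intersection of the pull-backs of $j$ general hyperplanes. The image of $Z'$ in $\Pi^{(N)}$ has dimension greater than $j$, so by Bertini's theorem $T$ is a smooth variety of dimension $\nu+1$. On $T$, the class $\alpha=\Lcal^\nu$ satisfies $\Lcal\cdot\alpha=0$ and $\xi\cdot\alpha>0$. Adjunction and Lemma \ref{LemmaNull} give
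\begin{equation}\label{EqnUpperK}
K_T\cdot\alpha\le\big((1+\lambda)\Lcal+t\psi+j\xi\big)\cdot\alpha=(tN+j)\,\xi\cdot\alpha.
\end{equation}

Some of the $\theta_i$ may coincide identically on $T$. Keep one from each group of equal ones, say $n'$ in total. Their differences still generate $\psi$, and $n'\ge3$ since $\psi\cdot\alpha>0$. They define a morphism $T\to\Pi_{n'}$ whose image meets $M_{n'}$ and which pulls $\mathcal O(1)$ back to $\psi$.

Let $E_T$ be the reduced divisor cut out by those coordinates $w_{ab}$ that do not vanish identically on $T$. After blowing up $T$, which does not affect \eqref{EqnUpperK}, we may assume that $E_T$ has simple normal crossings. Clearly $E_T\cdot\alpha\le\binom n2\xi\cdot\alpha$.

Let $m\in\Z$ be the least integer with $(K_T+2m\xi)\cdot\alpha>0$. Then $(K_T+2m\xi)\cdot\alpha\le2\xi\cdot\alpha$. Proposition \ref{PropRR} with $B=m\xi$, followed by \eqref{EqnUpperK}, gives
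$$
N\xi\cdot\alpha=\psi\cdot\alpha\le(K_T+2\xi+3E_T)\cdot\alpha\le\Big(tN+j+2+3\tbinom n2\Big)\xi\cdot\alpha.
$$
This proves \eqref{EqnThreshold}.

We may assume that $W'$ maps to $Y$. Then $K_{W'}$ is the pull-back of $K_Y$ plus an effective divisor, so $K_{W'}-(1-2n^2/N)\psi$ is pseudo-effective. The generically finite map $\pi:W'\to W$ is unramified over the codimension one points of $W-E$. Hence its ramification divisor $R$ satisfies $\pi_*R\le(\deg\pi)E$. Pushing forward, we find that $K_W+E-(1-2n^2/N)\psi$ is pseudo-effective. Let $N\to\infty$. \qed

\section{Thue--Mahler equations}

\subsection{Proof of Theorem \ref{ThmDiff}}
We may assume that $\epsilon$ is rational. The tuple $\theta$ defines a point $x\in M_n(L)$ with $h_\psi(x)=h(\theta)$. Let $S(x)$ be the set of primes of $\Q(x)$ at which some coordinate $\theta_i-\theta_j$ of the reduction of $x$ vanishes. The primes of $L$ above $S(x)$ lie in $S$. By Lemma \ref{LemmaKappa} it suffices to show that
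\begin{equation}\label{EqnInduction}
(1-\epsilon)h_\psi(x)\le\kappa(\Q(x),S(x))+O(1)
\end{equation}
for the points $x$ of $M_n$ of degree at most $r$. We prove this for the points lying on a given closed $\Q$-subvariety $Z\subseteq\Pi_n$, by induction on $\dim Z$. The case $Z=\Pi_n$ is the one we want, and the case $\dim Z=0$ is clear.

Suppose that $\dim Z>0$ and that $Z$ meets $M_n$. Take a resolution $g:W\to Z$ such that the reduced preimage $E$ of $\Pi_n-M_n$ has normal crossings. Then $\psi$ is big on $W$. Apply Theorem \ref{ThmGeom} to each geometric component of $W$. It shows that $K_W+E-(1-\epsilon/2)\psi$ is big. So a positive multiple of this class has a non-zero section over $\Q$, and away from the zeros of that section
$$
(1-\epsilon/2)h_\psi\le h_{K_W+E}+O(1).
$$
Choose a model of $W$ over a ring $\Z[1/q]$ to which $g$ extends. Where $g$ is an isomorphism we then have $S_E(x)\subseteq S(x)$. Theorem \ref{ThmVojta} with $A=\psi$ and $\eta=\epsilon/2$ gives \eqref{EqnInduction} outside a proper closed subset of $Z$. The induction hypothesis applies to the components of that subset.

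Resolutions, irreducible components and comparisons of heights are computable, and the section can be found by trying successive multiples. So the constant is effective. \qed

\subsection{Setup}
We keep the notation of Theorem \ref{ThmTM2}, assume $\epsilon<1$, and let implicit constants depend on $n$, $r$ and $\epsilon$. Over the splitting field $L$ write $F=\prod_i(b_iU-a_iV)$, and put $\rho_i=(a_i,b_i)$ and $P=(x,y)$. Let $\|\cdot\|_v$ be the maximum norm at a finite place $v$ of $L$ and the Euclidean norm at an infinite one. For $i\ne j$ define
$$
\lambda_{i,v}=-\log\frac{|\det(P,\rho_i)|_v}{\|P\|_v\|\rho_i\|_v},\qquad
\lambda_{ij,v}=-\log\frac{|\det(\rho_i,\rho_j)|_v}{\|\rho_i\|_v\|\rho_j\|_v}.
$$
These numbers are non-negative, and so are
$$
\delta_v=2\sum_{i<j}\lambda_{ij,v},\qquad
e_v=\sum_i\lambda_{i,v}-\max_{i\ne j}\big(\lambda_{i,v}+\lambda_{j,v}-\lambda_{ij,v}\big).
$$
Since $\sum_ih(\rho_i)=h(F)+O(1)$, the product formula gives
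\begin{equation}\label{EqnGlobal}
\sum_vn_v\sum_i\lambda_{i,v}=nh(P)+h(F)+O(1),\qquad\sum_vn_v\delta_v=(2n-2)h(F)+O(1).
\end{equation}

Choose an element of $\mathrm{SL}_2(K)$ taking $P$ to $(1,0)$, and let $\theta_i\in L$ be the image of the root $\rho_i$ on the affine line. Then
$$
\theta_i-\theta_j=\pm\frac{\det(\rho_i,\rho_j)}{\det(P,\rho_i)\det(P,\rho_j)},
$$
so $\log|\theta_i-\theta_j|_v=\lambda_{i,v}+\lambda_{j,v}-\lambda_{ij,v}-2\log\|P\|_v$. With \eqref{EqnGlobal} we get
\begin{equation}\label{EqnHeight}
(n-2)h(P)+h(F)=h(\theta)+\sum_vn_ve_v+O(1).
\end{equation}

Let $v$ lie above a prime $\pfrak$ of $K$, and scale $F$ and $P$ to be primitive at $\pfrak$. By Gauss's lemma,
$$
\sum_i\lambda_{i,v}=-\log|F(P)|_v,\qquad\delta_v=-\log|\mathrm{disc}(F)|_v.
$$
Put $S=S(F,P)$, and let $T$ be the set of primes $\pfrak\notin S$ above which $\delta_v>0$. Outside $S\cup T$ all the $\lambda_{i,v}$ and $\lambda_{ij,v}$ vanish. There the differences $\theta_i-\theta_j$ have equal valuations, and $L/K$ is unramified because the roots have distinct reductions. Theorem \ref{ThmDiff} and Lemma \ref{LemmaKappa} give
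\begin{equation}\label{EqnApply}
(1-\epsilon)h(\theta)\le\kappa(K,S\cup T)+O(1).
\end{equation}

\subsection{Controlling the local contributions}
The next lemma shows that the discriminant accounts for both the terms $e_v$ and the primes of $T$.

\begin{lemma}\label{LemmaLocal}
We have $e_v\le\delta_v/2$ for finite $v$, and $e_v\le\delta_v/2+O(1)$ for infinite $v$. If $v$ lies above $\pfrak\in T$ and $\varpi$ is a uniformizer of $K$ at $\pfrak$, then
$$
e_v-\log|\varpi|_v\le\delta_v.
$$
\end{lemma}
\begin{proof}
Label the roots so that $\lambda_{1,v}$ is maximal. For $i\ge2$ the triangle inequality for the chordal distance gives $\lambda_{i,v}\le\lambda_{1i,v}$, with an extra term $\log2$ if $v$ is infinite. Taking the pair $(1,2)$ in the definition of $e_v$, we get $e_v\le\lambda_{12,v}+\sum_{i\ge3}\lambda_{i,v}$. The first assertion follows.

Now let $\pfrak\in T$, so that $e_v=\min_{i\ne j}\lambda_{ij,v}$. The number $\delta_v$ is a positive integer multiple of $-\log|\varpi|_v$, which settles the case $e_v=0$. If $e_v>0$, all the roots have the same reduction. After a unimodular change of variables at $\pfrak$, every coefficient of $F$ other than that of $U^n$ is then divisible by $\pfrak$. The discriminant is homogeneous of degree $2n-2$ and has degree at most $n-1$ in the coefficient of $U^n$. So it is divisible by $\pfrak^{n-1}$. Thus $-\log|\varpi|_v\le\delta_v/2$, and we conclude by the first assertion.
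\end{proof}

\subsection{Proofs of Theorems \ref{ThmTM2} and \ref{ThmTM1}}
Summing Lemma \ref{LemmaLocal} over all places and using \eqref{EqnGlobal}, we obtain
$$
\sum_vn_ve_v+\kappa(K,S\cup T)\le(2n-2)h(F)+\kappa(K,S)+O(1).
$$
Together with \eqref{EqnHeight} and \eqref{EqnApply} this gives
$$
(1-\epsilon)\big((n-2)h(P)+h(F)\big)\le(2n-2)h(F)+\kappa(K,S)+O(1).
$$
Theorem \ref{ThmTM2} is trivial if $h(P)\le h(F)$. Otherwise the left side is at least $(n-2-n\epsilon)h(P)+h(F)$, and the theorem follows on replacing $\epsilon$ by $\epsilon/n$.

For $K=\Q$ we have $h(P)=\log X$ and $h(F)\le\log H$, and the primes of $S$ divide $F(x,y)$. This proves \eqref{EqnMain}. If we use only the first assertion of Lemma \ref{LemmaLocal}, then \eqref{EqnHeight} gives
$$
(n-2)h(P)\le(n-2)h(F)+h(\theta)+O(1).
$$
The primes of $T$ divide $D$, so \eqref{EqnMainD} follows from \eqref{EqnApply}. \qed

\section{From Thue to Mordell and Hall--Lang}

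\begin{proof}[Proof of Theorem \ref{ThmDisc}]
Let $F$ be the homogenization of the polynomial and let $P=(1,0)$. Then $S$ is empty and $T$ is the set of primes dividing $D$. For $v$ above $p$ we have $e_v=g_p\log p$, where $g_p=\min_{i\ne j}v_p(\theta_i-\theta_j)\ge0$. Lemma \ref{LemmaLocal} says that $g_p+1\le v_p(D)$ for $p\mid D$. By the definition of the height,
$$
\log\max_{i,j}|\theta_i-\theta_j|=h(\theta)+\sum_{p\mid D}g_p\log p.
$$
Hence \eqref{EqnApply} gives $(1-\epsilon)\log\max|\theta_i-\theta_j|\le\log|D|+O(1)$.
\end{proof}

For a solution of $y^2=x^3+k$, the polynomial $U^3-3xU+2y$ has discriminant $-108k$, and the squares of its roots add up to $6x$. So Theorem \ref{ThmDisc} contains Hall's bound. A general elliptic curve leads instead to a quartic.

\begin{proof}[Proof of Theorem \ref{ThmElliptic}]
Let $c_1,c_2,c_3$ be the roots of $U^3+AU+B$. Choose $u_i$ with $u_i^2=x-c_i$ and $u_1u_2u_3=y$. The four numbers $\pm u_1\pm u_2\pm u_3$ with an even number of minus signs are the roots $\theta_i$ of
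$$
U^4-6xU^2-8yU-(3x^2+4A)\in\Z[U].
$$
Up to sign their differences are the $2(u_i\pm u_j)$, so the discriminant is $2^{12}\prod_{i<j}(c_i-c_j)^2=-2^{12}\Delta$. Since $\sum\theta_i=0$ and $\sum\theta_i^2=12x$, Theorem \ref{ThmDisc} gives the bound.

For the optimality we recall the family of Elkies \cite{Watkins}. Take
$$
A=132,\qquad B=-144(8t-1),\qquad x=6(108t^4-120t^3+72t^2-28t+5).
$$
Then
$$
x^3+Ax+B=(18t^2-20t+6)\cdot72^2\,(54t^5-60t^4+45t^3-21t^2+6t-1)^2.
$$
The Pell conic $w^2=18t^2-20t+6$ has the point $(t,w)=(1,2)$, hence infinitely many integer points. For these, $x\asymp t^4$ and $\max\{|A|^3,B^2\}\asymp t^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmRoth}]
Let $F$ be the homogenized minimal polynomial of $\alpha$. Its Mahler measure is $O_n(H)$, so $|F(x,y)|\ll_nHX^n|\alpha-x/y|$. Combine this with \eqref{EqnMain}.
\end{proof}

\section{Optimality of the exponents}

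In this section we prove Theorem \ref{ThmOptimal}.

\subsection{Parts (a) and (c)}
Part (a) is a case of the following well-known fact.

\begin{lemma}\label{LemmaSmallRad}
Let $G\in\Z[U,V]$ be a form of degree $m\ge2$ without repeated zeros. There are infinitely many coprime pairs $(s,t)$ with $G(s,t)\ne0$ and $\rad(G(s,t))\ll_G\max\{|s|,|t|\}^{m-2}$.
\end{lemma}
\begin{proof}
If $G$ has two rational zeros, move them to $0$ and $\infty$ and take the points $2^k$. Otherwise $G(U,1)$ has an irrational root, and we choose a prime $p$ such that it has an irrational root $\rho\in\Z_p$. By Minkowski's theorem there is a non-zero integer pair with $\max\{|s|,|t|\}\le p^k$ and $|s-\rho t|_p\le p^{-2k}$. After division by $\gcd(s,t)$, it satisfies $|s-\rho t|_p\le\max\{|s|,|t|\}^{-2}$ and $0<|s-\rho t|_p\le p^{-k}$. As $k$ grows we obtain infinitely many pairs, and $\rad(G(s,t))\le p\,|G(s,t)|\,|G(s,t)|_p$ gives the bound.
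\end{proof}

For (c), define forms $A_k$ of degree $k-1$ by $A_1=1$, $A_2=U$ and $A_{k+1}=UA_k-V^2A_{k-1}$. By induction $A_k(t^2+1,t)=(t^{2k}-1)/(t^2-1)$. Hence
$$
F_t=A_{n+1}-tVA_n\qquad\text{satisfies}\qquad F_t(t^2+1,t)=1.
$$
The coefficients of $F_t$ are $O_n(|t|)$. The forms $A_{n+1}$ and $VA_n$ are coprime, so $F_t$ is irreducible over $\Q(t)$. By Hilbert's irreducibility theorem it is irreducible for infinitely many integers $t$. This proves (c).

\subsection{Extremal pairs}
An \emph{extremal pair of degree $n$} over a number field $K$ is a pair of rational functions $\phi,f$ over $K$, of degrees $n$ and $3$, such that $\phi\circ f$ has at most $n-1$ distinct fixed points in $\Pro^1(\overline K)$.

Such a pair gives the sequence required in (b). Write $\phi=F_0/F_1$ with coprime forms of degree $n$, and put $F_t=F_0-tF_1$ and $P_t=f(t)$. For all but finitely many $t\in K$, the form $F_t$ has non-zero discriminant and does not vanish at $P_t$. Moreover,
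$$
h(F_t)=h(t)+O(1),\qquad h(P_t)=3h(t)+O(1).
$$
Apart from a fixed finite set, $S(F_t,P_t)$ consists of primes at which $t$ is congruent to a fixed point of $\phi\circ f$. Choose a Galois-stable set of exactly $n-1$ points containing the fixed points. If $K=\Q$, apply Lemma \ref{LemmaSmallRad} to the form defining this set. In general, enlarge $K$ to contain the set, and take $t=2^k$ in a coordinate for which two of its points are $0$ and $\infty$. In both cases we get infinitely many $t$ with
$$
\kappa(K,S(F_t,P_t))\le(n-3)h(t)+O(1).
$$
Since $3(n-2)=(2n-3)+(n-3)$, the inequality in (b) follows.

For $n=3$ and $n=4$, extremal pairs over $\Q$ are given by the identities
$$
\begin{aligned}
x^3-xy^2+t(x^2y+y^3)&=8t^5,&(x,y)&=(t^3+t,\ 1-t^2),\\
7x^3y-4xy^3+t(9x^4-3x^2y^2+4y^4)&=t^9(75t^2-13)^2,\qquad&(x,y)&=(5t^3-t,\ 6t^2-1).
\end{aligned}
$$
Here $f=x/y$. The fixed points are $0,\infty$ in the first case and $0,\pm\sqrt{13/75}$ in the second. In particular, $t=2^k$ in the first identity gives cubic forms with $X\asymp H^3$ and $F(x,y)$ a power of $2$.

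\subsection{From Belyi maps to extremal pairs}
For four points of $\Pro^1$ with cross-ratio $\lambda$, put
$$
J=\frac{4(\lambda^2-\lambda+1)^3}{27\lambda^2(1-\lambda)^2},
$$
which does not depend on their order. Let
$$
j_0(Y)=\frac{4Y^3}{4Y^3-27(Y+1)}=\frac{4Y^3}{(Y-3)(2Y+3)^2}.
$$
This map has ramification types $(3)$, $(2,1)$, $(2,1)$ over $0$, $1$, $\infty$ and is unramified elsewhere. The formula $J=g_2^3/(g_2^3-27g_3^2)$ for the cubic $4Y^3-g_2Y-g_3$ shows that $\infty$ and the three solutions of $j_0(Y)=c$ have invariant $c$, for $c\ne0,1,\infty$.

\begin{lemma}\label{LemmaBelyi}
Let $\beta\in K(u)$ have degree $6n+6$. Suppose that the zeros of $\beta$ have orders divisible by $3$ and that those of $\beta-1$ have even order. Suppose that $\beta$ has four simple poles and at most $n-1$ other poles, all of even order. If the curve $j_0(Y)=\beta(u)$ is geometrically irreducible, then there is an extremal pair of degree $n$ over $K$.
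\end{lemma}
\begin{proof}
The normalization of the curve is a triple cover of the $u$-line. It is simply branched at the four simple poles and unramified elsewhere, so it has genus $0$. It carries a $K$-rational divisor of odd degree, so it is a projective line over $K$. Let $t$ be a coordinate on it. Then $u=f(t)$ with $\deg f=3$.

Both $t$ and $Y$ generate the cubic extension $K(t)/K(u)$. A linear relation among $1,t,Y,tY$ shows that $t$ is the image of $Y$ under an element of $\mathrm{PGL}_2(K(u))$. Let $\phi(u)$ be the image of $\infty$ under this element. If $t_1,t_2,t_3$ are the solutions of $f(t)=u$, then $\phi(u),t_1,t_2,t_3$ have invariant $\beta(u)$.

The curves $t=\phi(u)$ and $u=f(t)$ in $\Pro^1\times\Pro^1$ have intersection number $3\deg\phi+1$. Away from the four branch values the $t_i$ are distinct, and the order of the pole of $\beta$ is twice the intersection multiplicity. At a branch value with local parameter $\zeta$ we have, in suitable coordinates, $t_1,t_2=t_0\pm\sqrt\zeta+O(\zeta)$. If $\phi$ took the value $t_0$ there, a cross-ratio would tend to $-1$ and $\beta$ would be regular. If $\phi$ met $t_3$ with multiplicity $k\ge1$, then $\beta$ would have a pole of order $2k+1$. Neither is possible, so the curves do not meet over the branch values.

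Counting poles gives $2(3\deg\phi+1)+4=6n+6$, so $\deg\phi=n$. The intersection points, which correspond to the fixed points of $\phi\circ f$, are in bijection with the poles of even order.
\end{proof}

\emph{Every degree, over a number field.} Take the plane tree with two trivalent vertices and four leaves, and attach a loop at each leaf. The resulting trivalent plane graph has $9$ edges, four faces of length $1$ and one face of length $14$. Insert a chain of $n-2$ bigons in the central edge. The graph now has $3n+3$ edges, four faces of length $1$, $n-2$ faces of length $2$ and one face of length $4n+6$.

By the theory of dessins \cite{LZ}, this graph defines a function $\beta$ of degree $6n+6$ over a number field. The zeros of $\beta$ are triple, those of $\beta-1$ are double, and the orders of the poles are the lengths of the faces. If $j_0(Y)=\beta(u)$ were reducible, then $\beta$ would be the composite of $j_0$ with a map of degree $2n+2$. Its poles would then have order at most $4n+4$, which is false. So Lemma \ref{LemmaBelyi} applies.

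\emph{Infinitely many degrees, over $\Q$.} We start from the identity of \cite{BCHS}:
$$
a^3-b^2=27u^4+\tfrac{351}4u^2+216,
$$
where $a=u^6+4u^4+10u^2+6$ and $b=u^9+6u^7+21u^5+35u^3+\frac{63}2u$. The function $\beta_0=a^3/(a^3-b^2)$ has degree $18$, four simple poles and one pole of order $14$. As above, $j_0(Y)=\beta_0(u)$ is geometrically irreducible.

Let $N>1$ be coprime to $6$. On the genus one curve $w^2=a^3-b^2$, let $\mathfrak h$ be the class of a fibre of $u$. The map $Q\mapsto NQ-\frac{N-1}2\mathfrak h$ is defined over $\Q$. It is multiplication by $N$ when any ramification point of $u$ is taken as the origin. So it descends to a Latt\`es map $\Lambda\in\Q(u)$ of degree $N^2$. Over each simple pole of $\beta_0$, the map $\Lambda$ has one simple point and $(N^2-1)/2$ double points.

Thus $\beta=\beta_0\circ\Lambda$ has degree $6n+6$ with $n=3N^2-1$. It has four simple poles and at most $N^2+2(N^2-1)=n-1$ other poles, all of even order. The triple cover stays geometrically irreducible because $3\nmid\deg\Lambda$. Lemma \ref{LemmaBelyi} gives an extremal pair over $\Q$ for each of these $n$. This completes the proof of Theorem \ref{ThmOptimal}. \qed

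\begin{thebibliography}{99}

\bibitem{AMN} M. Adachi, Y. Matsuda, H. Nozawa, \emph{Harmonic measures and rigidity for surface group actions on the circle}. arXiv:2207.08411.

\bibitem{Alpoge} L. Alp\"oge, announcement of a proof of an effective form of Vojta's conjecture, December 7, 2026.

\bibitem{Baker} A. Baker, \emph{Contributions to the theory of Diophantine equations II}. Phil. Trans. Roy. Soc. London A 263 (1968), 193--208.

\bibitem{BCHS} B. Birch, S. Chowla, M. Hall, A. Schinzel, \emph{On the difference $x^3-y^2$}. Norske Vid. Selsk. Forh. 38 (1965), 65--69.

\bibitem{Birkar} C. Birkar, \emph{The augmented base locus of real divisors over arbitrary fields}. Math. Ann. 368 (2017), 905--921.

\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}. J. Amer. Math. Soc. 23 (2010), 405--468.

\bibitem{BombieriSchmidt} E. Bombieri, W. Schmidt, \emph{On Thue's equation}. Invent. Math. 88 (1987), 69--81.

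\bibitem{BugeaudGyory} Y. Bugeaud, K. Gy\H{o}ry, \emph{Bounds for the solutions of Thue--Mahler equations and norm form equations}. Acta Arith. 74 (1996), 273--292.

\bibitem{Chudnovsky} D. Chudnovsky, G. Chudnovsky, \emph{On the number of solutions of cubic and quartic Thue equations $F(x,y)=1$}. arXiv:2612.41015.

\bibitem{Danilov} L. Danilov, \emph{The Diophantine equation $x^3-y^2=k$ and Hall's conjecture}. Math. Notes 32 (1982), 617--618.

\bibitem{Dehornoy} P. Dehornoy, \emph{Braid groups and left distributive operations}. Trans. Amer. Math. Soc. 345 (1994), 115--150.

\bibitem{ELMNP} L. Ein, R. Lazarsfeld, M. Musta\c{t}\u{a}, M. Nakamaye, M. Popa, \emph{Asymptotic invariants of base loci}. Ann. Inst. Fourier 56 (2006), 1701--1734.

\bibitem{Elkies} N. Elkies, \emph{ABC implies Mordell}. Int. Math. Res. Not. (1991), no. 7, 99--109.

\bibitem{Feller} P. Feller, \emph{The slice-Bennequin inequality for the fractional Dehn twist coefficient}. Preprint (2022).

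\bibitem{FH} O. Fujino, K. Hashizume, \emph{Adjunction and inversion of adjunction}. Nagoya Math. J. 249 (2023), 119--147.

\bibitem{Granville} A. Granville, \emph{ABC allows us to count squarefrees}. Int. Math. Res. Not. (1998), no. 19, 991--1009.

\bibitem{Gyory} K. Gy\H{o}ry, \emph{Sur les polyn\^omes \`a coefficients entiers et de discriminant donn\'e}. Acta Arith. 23 (1973), 419--426.

\bibitem{JOP} K. Jeong, G. Oh, J. Park, \emph{Counting elliptic curves over $\Q$ by conductor}. arXiv:2612.24983.

\bibitem{Kazhdan} D. Kazhdan, \emph{On arithmetic varieties II}. Israel J. Math. 44 (1983), 139--159.

\bibitem{Kontsevich} M. Kontsevich, \emph{Intersection theory on the moduli space of curves and the matrix Airy function}. Comm. Math. Phys. 147 (1992), 1--23.

\bibitem{Lang} S. Lang, \emph{Conjectured Diophantine estimates on elliptic curves}. Arithmetic and geometry I, Progr. Math. 35, Birkh\"auser, 1983, 155--171.

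\bibitem{Langevin} M. Langevin, \emph{Cas d'\'egalit\'e pour le th\'eor\`eme de Mason et applications de la conjecture $(abc)$}. C. R. Acad. Sci. Paris 317 (1993), 441--444.

\bibitem{LZ} S. Lando, A. Zvonkin, \emph{Graphs on surfaces and their applications}. Springer, 2004.

\bibitem{Malyutin} A. Malyutin, \emph{Twist number of (closed) braids}. St. Petersburg Math. J. 16 (2005), 791--813.

\bibitem{Milnor} J. Milnor, \emph{On the existence of a connection with curvature zero}. Comment. Math. Helv. 32 (1958), 215--223.

\bibitem{OpenAI} OpenAI, \emph{Vojta's conjecture and strong Bombieri--Lang}. Preprint, December 11, 2026, \url{https://github.com/openai/math}.

\bibitem{Pasten} H. Pasten, \emph{Power-saving bounds for Thue--Mahler and Mordell equations}. arXiv:2608.23559.

\bibitem{Serre} J.-P. Serre, \emph{Local fields}. Grad. Texts in Math. 67, Springer, 1979.

\bibitem{Stark} H. Stark, \emph{Effective estimates of solutions of some Diophantine equations}. Acta Arith. 24 (1973), 251--259.

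\bibitem{Takayama} S. Takayama, \emph{On the uniruledness of stable base loci}. J. Differential Geom. 78 (2008), 521--541.

\bibitem{VojtaMoving} P. Vojta, \emph{Roth's theorem with moving targets}. Amer. J. Math. 118 (1996), 989--996.

\bibitem{Vojta} P. Vojta, \emph{A more general $abc$ conjecture}. Int. Math. Res. Not. (1998), no. 21, 1103--1116.

\bibitem{Watkins} M. Watkins, \emph{A note on integral points on elliptic curves}. J. Th\'eor. Nombres Bordeaux 18 (2006), 707--720.

\bibitem{Wood} J. Wood, \emph{Bundles with totally disconnected structure group}. Comment. Math. Helv. 46 (1971), 257--273.

\bibitem{Yamanoi} K. Yamanoi, \emph{The second main theorem for small functions and related problems}. Acta Math. 192 (2004), 225--294.

\end{thebibliography}
\end{document}
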